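\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\ca}{\mathcal}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}.\,}

\begin{document}

\title[Length rigidity in dimension two]
{Marked length spectra of two-dimensional metric spaces with nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C23, 53C24}
\keywords{Upper curvature bound; marked length spectrum; Gauss-Bonnet theorem; Fuchsian building}

\begin{abstract}
We prove that every locally $\CAT(0)$-metric on a closed surface of negative Euler characteristic is determined by its marked length spectrum. No regularity is assumed. We obtain the same conclusion for quotients of Fuchsian buildings with geodesic edges and non-singular vertices, and for surface amalgams with geodesic gluing curves, with arbitrary nonpositive curvature on the faces. In each case the rigidity holds among all compact geodesically complete two-dimensional locally $\CAT(0)$-spaces, polyhedral or not.
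\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\ca A$ be the class of compact, connected, geodesically complete, locally $\CAT(0)$ length spaces of dimension two. Their structure was described by Nagano, Shioya and Yamaguchi \cite{NSY1,NSY2}. Although such a space need not be a polyhedron, two features of surfaces survive:
\begin{itemize}
\item each simple loop in a space of directions is tangent to an embedded $\CAT(0)$-disk;
\item there is a Gauss-Bonnet theorem, and the curvature on the singular locus is controlled by the curvature of these disks.
\end{itemize}
Here we study an inverse problem for these spaces. Circles at infinity will play a role resembling that of loops of directions.

For $M\in\ca A$ and $g\in\pi_1(M)$, let $\ell_M(g)$ be the least length of a loop freely homotopic to $g$. We call $M$ {\it length rigid} if, for every $N\in\ca A$, every isomorphism $\phi:\pi_1(M)\to\pi_1(N)$ with $\ell_N\circ\phi=\ell_M$ is induced, up to conjugation, by an isometry $M\to N$.

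Whether the marked length spectrum $\ell_M$ determines a negatively curved Riemannian metric was asked by Burns and Katok \cite{BK}. For surfaces this was proved by Otal \cite{Ot1} and Croke \cite{Cr}; see \cite{CFF,GLP} for other smooth metrics. Among singular metrics, those with finitely many cone points were treated by Hersonsky and Paulin \cite{HP}, Bankovic and Leininger \cite{BL} and Constantine \cite{Co}, and those arising from Sinai billiards with finite horizon by Finamore and Leguil \cite{FL}. To our knowledge, the case of general metrics has remained open, even under a negative upper curvature bound. Our first result settles it.

\begin{thm}\label{thm:surface}
Every closed locally $\CAT(0)$-surface of negative Euler characteristic is length rigid.
\end{thm}

In particular, two such metrics on one surface with the same marked length spectrum differ by a homeomorphism homotopic to the identity. Their curvature measures may have a dense set of atoms and a singular continuous part.

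\medskip
We turn to spaces that branch. Let $W$ be the reflection group of a compact hyperbolic polygon whose angles have the form $\pi/m$. A {\it Fuchsian building} is a building of type $W$ in which each panel of type $s$ lies in $q_s+1$ chambers, where $1\le q_s<\infty$. We realize it as a two-complex whose chambers are copies of the polygon. The link of a vertex is then a generalized $m$-gon, and we call $m$ the {\it order} of the vertex.

A {\it surface amalgam} is a connected space obtained from finitely many compact surfaces with boundary, each of negative Euler characteristic, by gluing every boundary component homeomorphically onto one of finitely many circles. Each circle is to receive at least two components.

\begin{thm}\label{thm:building}
A space $M\in\ca A$ is length rigid in each of the following cases.
\begin{enumerate}
\item $M$ is homeomorphic to the quotient of a Fuchsian building by a free type-preserving action, the edges are geodesics, and at each vertex of order $m$ the two sides of every chamber make an angle $\ge\pi/m$.
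\item $M$ is homeomorphic to a surface amalgam, and the gluing circles are closed geodesics.
\end{enumerate}
\end{thm}

Constantine and Lafont \cite{CL} proved rigidity of piecewise hyperbolic metrics on such quotients of buildings, under a non-singularity condition at the vertices and within certain classes of negatively curved piecewise Riemannian metrics. Wu \cite{Wu} treated a class of negatively curved piecewise Riemannian amalgams. In Theorem \ref{thm:building} the faces carry arbitrary metrics of nonpositive curvature, and the competitor $N$ is not even assumed to be triangulable.

Both theorems are special cases of one result.

\begin{defn}\label{defn:sheet}
Let $X$ be the universal cover of $M\in\ca A$, and suppose that $\Gamma=\pi_1(M)$ is Gromov hyperbolic. A {\it sheet} is a closed convex subset $P\subset X$ homeomorphic to $\R^2$ whose ideal boundary $\pa P$ is a circle. A {\it sheet measure} is a $\Gamma$-invariant Borel measure $\nu$ on the set of sheets such that
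\[
0<\nu\{P\mid P\cap U\neq\emptyset\}<\infty
\]
for every nonempty bounded open set $U\subset X$.
\end{defn}

A sheet is determined by its boundary (Lemma \ref{lem:sheet}), and we topologize the set of sheets by the Hausdorff distance between boundaries.

\begin{thm}\label{thm:main}
If $M\in\ca A$ has Gromov hyperbolic fundamental group and its universal cover admits a sheet measure, then $M$ is length rigid.
\end{thm}

\begin{rem}
The hypothesis concerns only one of the two spaces compared. We do not prove that it can be dropped, so the problem remains open for general members of $\ca A$ with hyperbolic fundamental group.
\end{rem}

Section \ref{sec:prelim} collects known facts and translates the equality of length spectra into an identity for Busemann functions.

In Section \ref{sec:fill}, we show that each sheet of the first space has a counterpart in the second. The tool is the support of a homology class, as used by Bestvina, Kleiner and Sageev \cite{BKS} and by Lytchak and Stadler \cite{LS}.

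In Section \ref{sec:angle}, we prove that corresponding geodesics in corresponding sheets cross at equal angles. The plan of combining the Gauss-Bonnet inequality for triangles with a convexity inequality is Otal's \cite{Ot1}. We carry it out without a differentiable structure or a continuous conjugacy, deriving the required Crofton formula from the convexity of Busemann functions alone.

In Section \ref{sec:rigid}, we build the isometry and construct sheet measures for the spaces in Theorems \ref{thm:surface} and \ref{thm:building}.

\section{Preliminaries}\label{sec:prelim}

Our reference for $\CAT(0)$-spaces and hyperbolic groups is \cite{BH}. Homology is singular with integer coefficients.

\subsection{Basic results in dimension two}

Let $Y$ be a proper geodesically complete $\CAT(0)$-space of dimension two, and let $\bar Y=Y\cup\pa Y$. For $y\in Y$, we denote by $\Sigma_y=\Sigma_y(Y)$ the space of directions. Let
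\[
\log_y:\bar Y\setminus\{y\}\to\Sigma_y
\]
be the continuous map assigning to a point the direction in which it is seen from $y$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $($\cite{LN1}$)$ $\Sigma_y$ is a finite graph, possibly disconnected, whose simple loops have length $\ge2\pi$. The angle is the minimum of $\pi$ and the length metric.
\item $($\cite[Lemma 2.1]{NSY2}$)$ For $z,z'\in B(y,r)\setminus\{y\}$, the difference between the comparison angle $\tilde\angle zyz'$ and $\angle zyz'$ tends to $0$ uniformly as $r\to0$.
\item $($\cite[Theorem A]{Kl}$)$ $H_3(Y,U)=0$ for every open set $U\subset Y$.
\item $($\cite[Theorem 1.1]{LN2}, \cite[Lemma 2.6]{NSY2}$)$ $Y$ is a topological surface if and only if every $\Sigma_y$ is a circle. In that case, $\Sigma_y$ has length $2\pi$ for all but countably many $y$.
\end{enumerate}
\end{lem}

A point of a surface at which $\Sigma_y$ has length $2\pi$ is called {\it regular}. We need the Gauss-Bonnet theorem only in the following form.

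\begin{lem}[{\cite[II.2.9]{BH}}]\label{lem:GB}
The angle sum of a geodesic triangle in $Y$ is at most $\pi$. If it equals $\pi$, then the convex hull of the triangle is isometric to the solid Euclidean comparison triangle.
\end{lem}

\subsection{Lengths and Busemann functions}

From here to the end of Subsection \ref{ssec:main}, we fix $M,N\in\ca A$ with the same non-elementary hyperbolic fundamental group $\Gamma$ and with $\ell_M=\ell_N=:\ell$. Let $X$ and $Y$ be the universal covers. We identify $\pa X$ and $\pa Y$ with $Z:=\pa\Gamma$.

By \cite[Theorem 1.1]{NSY2}, $N$ is homotopy equivalent to a two-dimensional polyhedron. Thus $\Gamma$ has cohomological dimension at most two, and the formula $\dim\pa\Gamma={\rm cd}\,\Gamma-1$ of Bestvina and Mess \cite{BM} gives
\begin{equation}\label{eq:dim}
\dim Z\le1.
\end{equation}

The next lemma is a version of the known fact that lengths determine cross ratios (cf.~\cite{Ot2}).

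\begin{lem}\label{lem:buse}
There are continuous functions $B_\xi(z)$ on $Z\times(X\sqcup Y)$ and $D(\xi,\eta)$ on the set of pairs of distinct points of $Z$ with the following properties.
\begin{enumerate}
\item On each of $X$ and $Y$, $B_\xi$ is a Busemann function of $\xi$.
\item $B_\xi(z)+B_\eta(z)\ge D(\xi,\eta)$, with equality if and only if $z$ lies on a geodesic joining $\xi$ and $\eta$.
\item For $g\in\Gamma$, the number $B_{g\xi}(gz)-B_\xi(z)$ is independent of $z\in X\sqcup Y$.
\item If $c$ is a ray to $\xi$ in $X$ or $Y$, then $(B_\xi+B_\eta)(c(t))\to D(\xi,\eta)$ as $t\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $o\in X$. Put $\beta_z=d(z,\cdot)-d(z,o)$ for $z\in X$, and extend this continuously to $z\in\bar X$. For distinct $z,w\in\bar X$, set
\[
D^X(z,w):=\min_X(\beta_z+\beta_w).
\]
The minimum is attained exactly on the geodesics from $z$ to $w$. By hyperbolicity, these meet a compact set that can be chosen locally independently of $(z,w)$. Hence $D^X$ is continuous. For $\xi\in Z$ and $x\in X$, we have
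\begin{equation}\label{eq:beta}
\beta_\xi(x)=d(o,x)+D^X(\xi,x).
\end{equation}

Let $k^\pm$ denote the attracting and repelling points of $k\in\Gamma\setminus\{1\}$. Then $\ell(k)=\beta_{k^+}(k^{-1}x)-\beta_{k^+}(x)$ for all $x$. Suppose $g^\pm,h^\pm$ are distinct. Taking $k=g^nh^n$ and $x=g^no$, we get
\[
\ell(g^nh^n)=\beta_{(g^nh^n)^+}(h^{-n}o)+\beta_{(h^ng^n)^+}(g^{-n}o).
\]
Similarly $\ell(g^n)=\beta_{g^+}(g^{-n}o)$. Since $(g^nh^n)^+\to g^+$ and $(h^ng^n)^+\to h^+$, \eqref{eq:beta} shows that $\ell(g^nh^n)-\ell(g^n)-\ell(h^n)$ tends to
\[
D^X(g^+,h^-)+D^X(h^+,g^-)-D^X(g^+,g^-)-D^X(h^+,h^-).
\]
The same holds in $Y$, and the pairs $(g^+,g^-)$ are dense in $Z\times Z$. Therefore $F:=D^X-D^Y$ satisfies
\[
F(a,b)+F(c,d)=F(a,d)+F(c,b)
\]
for all distinct $a,b,c,d\in Z$. It follows that $\varphi(a):=\frac12(F(a,b)+F(a,c)-F(b,c))$ is independent of $b$ and $c$, and that $F(a,b)=\varphi(a)+\varphi(b)$.

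Set $D:=D^X$, and let $B_\xi$ be $\beta_\xi$ on $X$ and $\beta_\xi+\varphi(\xi)$ on $Y$. Then (1) and (2) hold. The expression in (3) has constant values $c_X(\xi)$ on $X$ and $c_Y(\xi)$ on $Y$. Both $c_X(\xi)+c_X(\eta)$ and $c_Y(\xi)+c_Y(\eta)$ equal $D(g\xi,g\eta)-D(\xi,\eta)$, so $c_X=c_Y$. Finally, (4) is unaffected by the normalization of the Busemann functions. It follows from \eqref{eq:beta} and continuity, with the base point $c(0)$.
\end{proof}

When equality holds in (2), we call $\xi$ an {\it antipode} of $\eta$ at $z$. This means that $\angle_z(\xi,\eta)=\pi$. By geodesic completeness, for $z,z'$ both in $X$ or both in $Y$,
\begin{equation}\label{eq:dist}
d(z,z')=\max_{\xi\in Z}\,(B_\xi(z)-B_\xi(z')).
\end{equation}

\subsection{Sheets}

We call a topological circle $C\subset Z$ {\it planar} if
\begin{equation}\label{eq:planar}
D(a,c)+D(b,d)\ge D(a,b)+D(c,d)
\end{equation}
whenever $a,b,c,d$ are distinct and lie on $C$ in this cyclic order, for either orientation. This property is the same whether it is read in $X$ or in $Y$.

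A sheet $P$ is geodesically complete (\cite[II.5.12]{BH}). Hence $\log_z(\pa P)$ is the circle $\Sigma_z(P)$ for every $z\in P$.

\begin{lem}\label{lem:sheet}
Let $P$ be a sheet in $X$ or $Y$, and let $C=\pa P$.
\begin{enumerate}
\item A complete geodesic $\gamma\subset P$ divides $P$ into two closed convex half-planes $H^\pm$. Their ideal boundaries are the two closed arcs of $C$ between the endpoints of $\gamma$.
\item $C$ is planar.
\item A point $z$ belongs to $P$ if and only if every $\zeta\in Z$ has an antipode in $C$ at $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The half-planes are given by the Jordan-Schoenflies theorem, and they are convex because $\gamma$ is. A ray from $\gamma(0)$ to a point of $\pa H^+\cap\pa H^-$ lies in both half-planes, hence in $\gamma$. A ray from $\gamma(0)$ through a point of $H^\pm\setminus\gamma$ never returns to $\gamma$. Thus $\pa H^+$ and $\pa H^-$ partition the complement in $C$ of the endpoints of $\gamma$ into two nonempty relatively closed sets.

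(2) By (1), geodesics in $P$ from $a$ to $c$ and from $b$ to $d$ meet at some point $z$. The left side of \eqref{eq:planar} equals $(B_a+B_b+B_c+B_d)(z)$, which is at least the right side.

(3) Open balls of radius $\pi$ in $\Sigma_z$ contain no simple loop. So if $z\in P$, every direction makes the angle $\pi$ with a point of $\Sigma_z(P)$. If $z\notin P$, let $p\in P$ be the nearest point, and extend $[z,p]$ beyond $p$ to a ray ending at $\zeta$. Any antipode of $\zeta$ at $z$ is the endpoint of a ray from $p$ through $z$. The convex function $d(\cdot,P)$ is unbounded on that ray, so the endpoint is not in $C$.
\end{proof}

\section{Construction of sheets}\label{sec:fill}

The goal of this section is the following.

\begin{thm}\label{thm:fill}
Every planar circle $C\subset Z$ is the boundary of a unique sheet in $Y$.
\end{thm}

This is an analogue at infinity of the existence of disks tangent to loops of directions (\cite[Theorem 2.11]{NSY2}). The inequality \eqref{eq:planar} is what makes the surface convex.

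\subsection{Monotonicity}

\begin{lem}\label{lem:mono}
Let $C$ be planar, and let $z\in X\sqcup Y$. Suppose that every point of $C$ has an antipode in $C$ at $z$. Then $f:=\log_z|_C$ has connected fibers. In particular, $f$ is a monotone map of degree $\pm1$ onto a simple loop in $\Sigma_z$.
\end{lem}

\begin{proof}
We write $a\perp b$ if $a$ and $b$ are antipodal at $z$. By \eqref{eq:planar} and Lemma \ref{lem:buse}(2), for distinct $a,b,c,d$ in cyclic order,
\begin{equation}\label{eq:rule}
a\perp b,\ c\perp d\quad\Longrightarrow\quad a\perp c,\ b\perp d.
\end{equation}
Put $A(a):=\{b\in C\mid a\perp b\}$. This is a nonempty compact subset of $C\setminus\{a\}$.

We first show that $A(a)$ is connected. Let $e$ lie strictly between $b,b'\in A(a)$ in $C\setminus\{a\}$, and choose $e'\in A(e)$. If $e'=a$, then $e\in A(a)$. Otherwise we may assume that $e'$ and $b$ lie in the same component of $C\setminus\{a,e\}$. Then \eqref{eq:rule} applied to $e',e,b',a$ gives $e\in A(a)$.

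Now suppose $f(a)=f(a')$ with $a\ne a'$, and put $A:=A(a)=A(a')$. Let $I$ be the closed arc from $a$ to $a'$ that misses $A$, and let $e$ be an interior point of $I$. We claim $A(e)=A$. For $b\in A$, the connected set $A(b)$ contains $a$ and $a'$ but not $b$, so it contains $I$. Hence $A\subset A(e)$. Conversely, take $b\in A$ and $e'\in A(e)\setminus\{b\}$. We may assume that $e'$ and $a'$ lie in the same component of $C\setminus\{e,b\}$. Then \eqref{eq:rule} applied to $e,e',b,a$ gives $e'\in A$.

Let $b$ be an endpoint of $A$. It is a limit of points outside $A$. By the claim, the distance from $f(e)$ to $f(b)$ in the length metric of $\Sigma_z$ is exactly $\pi$ for all $e\in I$. Metric spheres in a finite graph are finite, so $f$ is constant on $I$.

Thus the fibers of $f$ are connected. Since $f$ is not constant, the last assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fill}}

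Uniqueness follows from Lemma \ref{lem:sheet}(3). Orient $C$, and define
\[
Q:=\{y\in Y\mid C\text{ is not null-homologous in }\bar Y\setminus\{y\}\}.
\]
Singular chains have compact support, so $Q$ is closed.

\begin{lem}\label{lem:support}
\begin{enumerate}
\item If $K\subset Y\setminus Q$ is compact, then $C$ is null-homologous in $\bar Y\setminus K$.
\item $Q$ is nonempty.
\item Every geodesic segment in $Y$ ending at a point of $Q$ extends beyond that point to a ray with endpoint in $C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\bar Y$ is contractible, excision gives $H_1(\bar Y\setminus K)\cong H_2(Y,Y\setminus K)$. By Lemma \ref{lem:basic}(3) and the Mayer-Vietoris sequence, the map
\[
H_2(Y,Y\setminus(K_1\cup K_2))\to H_2(Y,Y\setminus K_1)\oplus H_2(Y,Y\setminus K_2)
\]
is injective for compact $K_1,K_2$. The conclusion holds for a small compact neighborhood of each point of $K$, and therefore for $K$.

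(2) By \eqref{eq:dim}, the identity of $C$ extends to a map $Z\to C$ (\cite[Theorem VI.4]{HW}). It extends further to a neighborhood of $Z$ in $\bar Y$. So $C$ is not null-homologous in the complement of some compact subset of $Y$, and (1) applies.

(3) If a segment $[z,y]$ has no such extension, then the rays from $z$ to $C$ contract $C$ in $\bar Y\setminus\{y\}$.
\end{proof}

By (3), Lemma \ref{lem:mono} applies at every $y\in Q$. Let $S_y:=\log_y(C)$ be the resulting simple loop.

\begin{lem}\label{lem:ray}
Every ray from a point of $Q$ to a point of $C$ lies in $Q$.
\end{lem}

\begin{proof}
Let $y\in Q$, $w\in S_y$ and $r>0$. We claim that $Q$ meets the compact set
\[
K:=\{z\in Y\mid d(y,z)=r,\ \log_yz=w\}.
\]
Let $T$ be the cone of radius $2r$ over $\Sigma_y$. The map
\[
z\mapsto(\min\{d(y,z),2r\},\ \log_yz)
\]
sends $\bar Y\setminus K$ into $T\setminus\{(r,w)\}$, and sends $C$ onto $\{2r\}\times S_y$ with degree $\pm1$. Now $T$ is a contractible two-complex. The only two-chain bounded by $\{2r\}\times S_y$ is the cone over $S_y$, which contains $(r,w)$. Hence $C$ is not null-homologous in $\bar Y\setminus K$, and the claim follows from Lemma \ref{lem:support}(1).

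Let $c$ be a ray from a point of $Q$ to $\xi\in C$, and put $h(t):=d(c(t),Q)$. Fix $t$, a point $y\in Q$ nearest to $c(t)$, and the ray $c_y$ from $y$ to $\xi$. The claim gives $z_r\in Q$ with $d(y,z_r)=r$ and $\log_yz_r=\log_y\xi$. By Lemma \ref{lem:basic}(2), $d(z_r,c_y(r))=o(r)$. The distance between asymptotic rays is nonincreasing, so
\[
h(t+r)\le d(c(t+r),c_y(r))+o(r)\le h(t)+o(r).
\]
Thus the Lipschitz function $h$ is nonincreasing. As $h(0)=0$, it vanishes.
\end{proof}

Given $y,z\in Q$, extend $[y,z]$ beyond $z$ to a ray ending in $C$. By Lemma \ref{lem:ray}, this ray lies in $Q$. It follows that $Q$ is convex and geodesically complete, that $\pa Q=C$, and that $\Sigma_y(Q)=S_y$. By Lemma \ref{lem:basic}(4), $Q$ is a surface. Being contractible, it is homeomorphic to $\R^2$. This proves Theorem \ref{thm:fill}. \qed

\section{Comparison of angles}\label{sec:angle}

\subsection{Crofton formula}

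Let $P$ be a sheet in $X$ or $Y$ with oriented boundary $C$. Let $\ca G(C)$ be the set of ordered pairs of distinct points of $C$. For $g=(\eta,\xi)\in\ca G(C)$, we write $-g=(\xi,\eta)$. Let $C^+$ be the positively oriented open arc from $\xi$ to $\eta$, and $C^-$ the other open arc. We say that the elements of $C^-\times C^+$ {\it cross $g$ positively}.

Take a geodesic $\gamma$ in $P$ from $\eta$ to $\xi$. We always use the arc-length parameter
\begin{equation}\label{eq:param}
s=\tfrac12(B_\eta-B_\xi).
\end{equation}
For $a\in C^+$ and $b\in C^-$, put
\[
\theta_a(s):=\angle_{\gamma(s)}(\xi,a),\qquad \theta_b(s):=\angle_{\gamma(s)}(\eta,b).
\]
We consider only those $s$ for which $\gamma(s)$ is regular in $P$. The first variation formula gives
\begin{equation}\label{eq:first}
(B_a\circ\gamma)'=-\cos\theta_a,\qquad (B_b\circ\gamma)'=\cos\theta_b.
\end{equation}
By convexity, $\theta_a$ is nondecreasing and $\theta_b$ is nonincreasing in $s$.

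For fixed $s$, Lemma \ref{lem:mono} shows that $\theta_a(s)$ runs monotonically from $0$ to $\pi$ as $a$ moves from $\xi$ to $\eta$. The same is true of $\theta_b(s)$ as $b$ moves from $\eta$ to $\xi$. So for all but countably many $\theta\in(0,\pi)$, there are unique $a$ and $b$ with $\theta_a(s)=\theta_b(s)=\theta$. We then set
\[
g_\gamma(s,\theta):=(b,a)\in C^-\times C^+.
\]
The rays from $\gamma(s)$ to $a$ and $b$ form a geodesic, which crosses $\gamma$ at the angle $\theta$.

\begin{prop}\label{prop:crofton}
There is a Radon measure $\mu_C$ on $\ca G(C)$ such that
\begin{equation}\label{eq:box}
\mu_C([b,b']\times[a,a'])=|D(a,b)+D(a',b')-D(a,b')-D(a',b)|
\end{equation}
for all disjoint arcs $[b,b']$ and $[a,a']$. For every $\gamma$ as above, $g_\gamma$ pushes $\sin\theta\,ds\,d\theta$ forward to the restriction of $\mu_C$ to $C^-\times C^+$.
\end{prop}

\begin{proof}
Let $a\in C^+$ and $b\in C^-$. Consider the set of $(s,\theta)$ for which $g_\gamma(s,\theta)$ starts between $\eta$ and $b$ and ends between $\eta$ and $a$. Up to a null set, it is $\{\theta_a(s)<\theta<\theta_b(s)\}$.

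A geodesic in $P$ from $b$ to $a$ meets $\gamma$, so the convex function $(B_a+B_b)\circ\gamma$ has minimum $D(a,b)$. By \eqref{eq:first}, for large $t$, the part of our set with $s\ge-t$ has measure
\[
\int_{-t}^\infty\max\{\cos\theta_a-\cos\theta_b,0\}\,ds=(B_a+B_b)(\gamma(-t))-D(a,b).
\]
Take the alternating sum over the four corners of a box in $C^-\times C^+$. The terms involving $\gamma(-t)$ cancel. Letting $t\to\infty$, we see that the push-forward satisfies \eqref{eq:box}. Hence the measures obtained from different $\gamma$ agree on overlaps, and together they define $\mu_C$.
\end{proof}

By \eqref{eq:box}, $\mu_C$ is the same for $X$ and $Y$. It is invariant under $g\mapsto-g$ and depends $\Gamma$-equivariantly on $C$. The pairs with a prescribed endpoint form a null set.

\begin{lem}\label{lem:strip}
For $\mu_C$-almost every pair, there is only one geodesic in $P$ joining it. Consequently, each $g_\gamma$ is an isomorphism of measure spaces modulo null sets.
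\end{lem}

\begin{proof}
Fix a regular point $z\in P$ and $w>0$. Let $F\subset\Sigma_z(P)$ be the closed set of directions of center lines of flat strips of width $2w$ in $P$. We claim that $F$ is null. Otherwise, by the Lebesgue density theorem, for each $n$ there are arbitrarily small $\delta>0$ such that $F$ contains an arithmetic progression with $n+1$ terms and step $\delta$. Let $c_0,\dots,c_n$ be the corresponding center rays from $z$, and put $L=w/\delta$. Up to time $L$, the ray $c_{j+1}$ stays inside the strip around $c_j$. Hence $d(c_0(L),c_n(L))\le nw$. On the other hand, triangle comparison gives
\[
d(c_0(L/2),c_n)\ge(L/2)\sin n\delta.
\]
For small $\delta$, the triangle $z\,c_0(L)\,c_n(L)$ is therefore not $nw/3$-slim. This contradicts hyperbolicity when $n$ is large.

It follows that the set $E$ of all $(s,\theta)$ whose direction is tangent to the center line of some flat strip is null. Suppose that $g_\gamma(s,\theta)$ is joined by a second geodesic in $P$. The two geodesics bound a flat strip, which $\gamma$ crosses at the constant angle $\theta$. Then $E$ contains $I\times\{\theta\}$ for an open interval $I$. By Fubini's theorem, this happens only for a null set of $\theta$. Proposition \ref{prop:crofton} now gives the first assertion. The second follows because a unique geodesic determines its crossing point and angle with $\gamma$.
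\end{proof}

\subsection{The averaged Gauss-Bonnet inequality}

From now on, let $\nu$ be a sheet measure for $X$. We lift it to the set of sheets with oriented boundary. For a sheet $P\subset X$ with boundary $C$, let $Q\subset Y$ be the sheet with the same boundary, given by Lemma \ref{lem:sheet}(2) and Theorem \ref{thm:fill}. By Lemma \ref{lem:sheet}(3), the conditions $x\in P$ and $y\in Q$ are closed in $(C,x)$ and $(C,y)$. Thus the objects below depend measurably on $P$. We discard null sets without further mention.

Consider the measure spaces
\begin{align*}
\ca T&:=\{(P,g,s)\mid g\in\ca G(C),\ s\in\R\},\\
\ca L&:=\{(P,g_1,g_2)\mid g_2\text{ crosses }g_1\text{ positively}\},
\end{align*}
with the measures
\[
d\lambda:=ds\,d\mu_C(g)\,d\nu(P),\qquad dm:=d\mu_C(g_2)\,d\mu_C(g_1)\,d\nu(P).
\]
An element $v=(P,g,s)$ determines, through \eqref{eq:param}, a point of $P$ and a point of $Q$. We call the former the {\it foot} of $v$. By Lemma \ref{lem:buse}(3), the actions on $X$ and $Y$ induce the same action of $\Gamma$ on $\ca T$. Both $\lambda$ and $m$ are $\Gamma$-invariant.

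\begin{lem}\label{lem:finite}
$0<\lambda(\ca T/\Gamma)<\infty$.
\end{lem}

\begin{proof}
Positivity is clear. The feet of a suitable fundamental domain lie in a ball $B(o,r)\subset X$. So it suffices to bound, uniformly in $P$, the measure of the geodesics of $P$ meeting this ball.

Let $A$ be a maximal $1$-separated subset of $P\cap B(o,r+2)$. Its cardinality is bounded independently of $P$. From any point of a geodesic in $P$, a ray issues into each half-plane making angles $\ge\pi/2$ with the geodesic. Along these rays the distance from the geodesic grows at unit rate. Hence a geodesic meeting $B(o,r)$ strictly separates two points of $A$. By Proposition \ref{prop:crofton}, the geodesics separating two points $p,q$ have measure at most $4d(p,q)$.
\end{proof}

We normalize $\lambda(\ca T/\Gamma)=1$. For $(P,g_1,g_2)\in\ca L$, let $s_X$ and $\theta_X$ be the parameter on $g_1$ and the angle at which the two geodesics cross in $P$. Define $s_Y$ and $\theta_Y$ in the same way in $Q$. By Proposition \ref{prop:crofton} and Lemma \ref{lem:strip}, the maps
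\[
I_X:=((P,g_1,s_X),\theta_X),\qquad I_Y:=((P,g_1,s_Y),\theta_Y)
\]
are equivariant isomorphisms
\begin{equation}\label{eq:iso}
(\ca L,m)\to(\ca T\times(0,\pi),\ \lambda\otimes\sin\theta\,d\theta).
\end{equation}

\begin{thm}\label{thm:angle}
$\theta_X=\theta_Y$ almost everywhere on $\ca L$.
\end{thm}

Put $\Theta:=\theta_Y\circ I_X^{-1}$. If $I_X(P,g_1,g_2)=(v,\theta)$, let $R_\theta v$ be the element $(P,g_2,s)$ of $\ca T$ with the same foot as $v$. The map $(P,g_1,g_2)\mapsto(P,g_2,-g_1)$ preserves $m$. In the coordinates $I_X$, it is $(v,\theta)\mapsto(R_\theta v,\pi-\theta)$. Therefore
\begin{equation}\label{eq:rot}
\text{$R_\theta$ preserves $\lambda$ for almost every $\theta$.}
\end{equation}

Let $\theta_1,\theta_2>0$ with $\theta_1+\theta_2<\pi$. Let $g_i=(\eta_i,\xi_i)$, $i=1,2,3$, be the pairs underlying $v$, $R_{\theta_1}v$ and $R_{\theta_1+\theta_2}v=R_{\theta_2}R_{\theta_1}v$. By \eqref{eq:iso} and \eqref{eq:rot}, for almost every $(v,\theta_1,\theta_2)$, each $g_i$ is joined by a unique geodesic in $Q$, and any two of these cross at a regular point $y_{ij}$. The crossing angles are
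\[
\Theta_{12}=\Theta(v,\theta_1),\quad\Theta_{23}=\Theta(R_{\theta_1}v,\theta_2),\quad\Theta_{13}=\Theta(v,\theta_1+\theta_2).
\]

\begin{lem}\label{lem:triangle}
Either the three points $y_{ij}$ coincide, or they span a triangle with angles $\Theta_{12}$, $\Theta_{23}$ and $\pi-\Theta_{13}$. In the latter case, the side of $g_1$ containing the triangle is determined by the order of $y_{12}$ and $y_{13}$ on $g_1$. In both cases,
\begin{equation}\label{eq:super}
\Theta_{12}+\Theta_{23}\le\Theta_{13}.
\end{equation}
\end{lem}

\begin{proof}
The endpoints lie on $C$ in the order $\xi_1,\xi_2,\xi_3,\eta_1,\eta_2,\eta_3$. If two of the $y_{ij}$ coincide, then all do, and Lemma \ref{lem:mono} gives equality in \eqref{eq:super}.

Suppose that $y_{12}$ precedes $y_{13}$ on $g_1$. Then $y_{12}$ is on the side of $g_3$ containing $\eta_1$ and $\eta_2$, so it precedes $y_{23}$ on $g_2$. Also $y_{13}$ is on the side of $g_2$ containing $\xi_1$ and $\eta_3$, so it precedes $y_{23}$ on $g_3$. Thus the triangle lies on the side of $g_1$ containing $\xi_2$, and its angles are
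\[
\angle_{y_{12}}(\xi_1,\xi_2),\quad\angle_{y_{23}}(\eta_2,\eta_3),\quad\angle_{y_{13}}(\eta_1,\xi_3).
\]
These are the stated ones, since the vertices are regular. In the other case all orders, and the side, are reversed. Lemma \ref{lem:GB} now gives \eqref{eq:super}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:angle}]
Set
\[
G(\theta):=\int_{\ca T/\Gamma}(\Theta(v,\theta)-\theta)\,d\lambda(v).
\]
By \eqref{eq:rot} and \eqref{eq:super}, $G(\theta_1)+G(\theta_2)\le G(\theta_1+\theta_2)$ almost everywhere. Integration over the triangle $\theta_1+\theta_2<\pi$ yields
\begin{equation}\label{eq:G}
\int_0^\pi(3\theta-2\pi)\,G(\theta)\,d\theta\ge0.
\end{equation}

Choose $\Phi:(0,\pi)\to\R$ with $\Phi'(\theta)=(3\theta-2\pi)/\sin\theta$. Then
\[
\Phi''(\theta)\sin^2\theta=3\sin\theta+(2\pi-3\theta)\cos\theta.
\]
The last term is negative only on $(\pi/2,2\pi/3)$, and there the sum is at least $3\sqrt3/2-\pi/4>0$. Hence $\Phi$ is strictly convex. Its singularities at the endpoints are logarithmic, so it is integrable.

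By \eqref{eq:iso}, both $\theta_X$ and $\theta_Y$ have the distribution $\sin\theta\,d\theta$ on $\ca L/\Gamma$. So $\Phi(\theta_X)$ and $\Phi(\theta_Y)$ have the same integral, and
\begin{multline*}
\int_{\ca L/\Gamma}\bigl\{\Phi(\theta_Y)-\Phi(\theta_X)-\Phi'(\theta_X)(\theta_Y-\theta_X)\bigr\}\,dm\\
=-\int_0^\pi(3\theta-2\pi)\,G(\theta)\,d\theta.
\end{multline*}
The right side is nonpositive by \eqref{eq:G}. The integrand on the left is nonnegative, and it is positive wherever $\theta_Y\ne\theta_X$. This proves the theorem.
\end{proof}

\section{Rigidity Theorem}\label{sec:rigid}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:main}

For a sheet $P$ and $g=(\eta,\xi)\in\ca G(C)$, let $\gamma\subset P$ and $\hat\gamma\subset Q$ be the geodesics from $\eta$ to $\xi$, parametrized by \eqref{eq:param}. The next two lemmas hold for almost every $(P,g)$.

\begin{lem}\label{lem:shift}
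There is a constant $c$ such that $g_{\hat\gamma}(s+c,\theta)=g_\gamma(s,\theta)$ for almost every $(s,\theta)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:angle}, the isomorphism $g_{\hat\gamma}^{-1}\circ g_\gamma$ has the form $(s,\theta)\mapsto(\sigma(s,\theta),\theta)$. So $\sigma(\cdot,\theta)$ preserves the Lebesgue measure for almost every $\theta$.

By the monotonicity of $\theta_a$ and $\theta_b$ in $s$, both endpoints of $g_\gamma(s,\theta)$ move weakly toward $\xi$ as $s$ increases. By Lemma \ref{lem:strip}, at least one of them moves strictly. The same holds for $\hat\gamma$. Hence $\sigma(\cdot,\theta)$ is increasing on a set of full measure, and
\[
\sigma(s,\theta)=s+c(\theta).
\]

Suppose that $c$ is not constant almost everywhere. By Fubini's theorem, there are $\theta<\tilde\theta$ with $c(\theta)\ne c(\tilde\theta)$ such that, for almost every $s$, Theorem \ref{thm:angle} and Lemma \ref{lem:triangle} apply to the triple $g$, $g_\gamma(s,\theta)$, $g_\gamma(s,\tilde\theta)$. In $Q$ we obtain a triangle with base $[\hat\gamma(s+c(\theta)),\hat\gamma(s+c(\tilde\theta))]$ and with angles $\theta$, $\tilde\theta-\theta$ and $\pi-\tilde\theta$. By Lemma \ref{lem:GB}, its convex hull $\Delta_s$ is a Euclidean triangle. All the $\Delta_s$ are congruent and lie in the same half-plane $H$ of $\hat\gamma$.

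Let $p_s$ be the midpoint of the base, and let $r>0$ be smaller than its distance from the other two sides. These two sides form the frontier of the disk $\Delta_s$ in $H$. Hence the connected set $H\cap B(p_s,r)$ lies in $\Delta_s$ and is a Euclidean half-disk. The points $p_s$ are dense in $\hat\gamma$. Therefore the points of $H$ at distance $r/4$ from $\hat\gamma$ form a complete local geodesic. It is a second geodesic in $Q$ from $\eta$ to $\xi$, contrary to Lemma \ref{lem:strip}.
\end{proof}

The use of antipodes at the end of the next proof is in the spirit of Biswas \cite{Bi}.

\begin{lem}\label{lem:equal}
$B_\zeta(\gamma(s))=B_\zeta(\hat\gamma(s))$ for all $\zeta\in Z$ and $s\in\R$.
\end{lem}

\begin{proof}
Let $a\in C\setminus\{\eta,\xi\}$, and let $\hat\theta_a$ be its angle function along $\hat\gamma$. For fixed $s$, the number $\theta_a(s)$ is the value of $\theta$ at which an endpoint of $g_\gamma(s,\theta)$ passes $a$. So Lemma \ref{lem:shift} gives $\hat\theta_a(s+c)=\theta_a(s)$ almost everywhere. By \eqref{eq:first},
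\[
u(a):=B_a(\hat\gamma(s+c))-B_a(\gamma(s))
\]
is independent of $s$. By \eqref{eq:param}, the same expression equals $-c$ for $a=\xi$ and $c$ for $a=\eta$. We apply Lemma \ref{lem:buse}(4) in both spaces. Letting $s\to\infty$ gives $u(a)-c=0$, and letting $s\to-\infty$ gives $u(a)+c=0$. Thus $c=0$, and the assertion holds for $\zeta\in C$.

Put $x=\gamma(s)$ and $y=\hat\gamma(s)$, and let $\zeta\in Z$ be arbitrary. By Lemma \ref{lem:sheet}(3), $\zeta$ has an antipode $a\in C$ at $x$. Hence
\[
B_\zeta(x)=D(\zeta,a)-B_a(x)=D(\zeta,a)-B_a(y)\le B_\zeta(y).
\]
An antipode at $y$ gives the opposite inequality.
\end{proof}

Let $V$ be the set of $x\in X$ for which there is a point $f(x)\in Y$ with $B_\zeta(f(x))=B_\zeta(x)$ for all $\zeta\in Z$. By \eqref{eq:dist}, $f(x)$ is unique and $f$ preserves distances. As $Y$ is complete, $V$ is closed.

A nonempty open subset of $X$ meets a set of sheets of positive measure. In each of them it contains a segment, and this segment is crossed by a set of geodesics of positive measure. By Lemma \ref{lem:equal}, the open set meets $V$. Hence $V=X$.

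By Lemma \ref{lem:buse}(3), $f$ is equivariant. Its image is closed and convex, and $d(\cdot,f(X))$ is bounded on $Y$ by cocompactness. If there were $y\notin f(X)$, this convex function would be unbounded on a ray starting in $f(X)$ and passing through $y$. Thus $f$ is onto, and it descends to the required isometry $M\to N$. This proves Theorem \ref{thm:main}. \qed

\subsection{Construction of sheet measures}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The fundamental group is hyperbolic with circle boundary, and the universal cover is itself a sheet. Apply Theorem \ref{thm:main} with the Dirac measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:building}]
(1) The standard piecewise hyperbolic metric of the building $X$ is $\CAT(-1)$, and its apartments are convex hyperbolic planes. By cocompactness, the given metric is quasi-isometric to it. So $\Gamma$ is hyperbolic, and every apartment is a closed plane with circle boundary.

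\head{Convexity}
By \cite[II.4.14]{BH}, it suffices to show that an apartment $P$ is locally convex in the given metric. Let $x\in P$, and take a ball around $x$ that meets only open cells whose closures contain $x$. Suppose that a geodesic $c$ in this ball meets $P$ exactly at its two endpoints. The endpoints lie on edges, but not on a common edge, because edges are geodesics. Hence $x$ is a vertex, say of order $m$, and $x\notin c$.

The geodesic $c$ meets each edge in a connected set. It therefore passes successively through distinct edges $e_0,\dots,e_k$ at $x$, where consecutive ones are sides of a chamber outside $P$. Together with the shorter path from $e_k$ to $e_0$ in $P$, this gives a cycle of length at most $k+m$ in the link. The link has girth $2m$, so $k\ge m$. Choose $p_i\in c\cap e_i$. By Alexandrov's lemma,
\[
\pi\le\sum_{i=1}^k\angle p_{i-1}xp_i\le\sum_{i=1}^k\tilde\angle p_{i-1}xp_i\le\tilde\angle p_0xp_k<\pi.
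\]
This is absurd, so every apartment is a sheet.

\head{The measure}
Averaging over apartments is also used in \cite{CL}; we give a direct construction of the measure. An {\it embedding} of a subset of $W$ is a map to the set of chambers that preserves the Weyl distance. Every embedding extends to $W$ (\cite[Theorem 5.73]{AB}), and the extension is unique on the convex hull of the subset. Convex hulls of finite sets are finite.

Let $K\subset W$ be finite and convex, and let $u\in K$ and $us\notin K$ for a generator $s$. Then $K$ lies on one side of the wall between $u$ and $us$. So an embedding $\psi$ of $K$ extends to $us$ by any of the $q_s$ other chambers $s$-adjacent to $\psi(u)$. By induction, for nonempty finite convex sets $K\subset K'$, all embeddings of $K$ have the same number $n(K,K')$ of extensions to $K'$. The number $n(K):=n(\{u\},K)$ is independent of $u\in K$, since for both $u$ and $us$ in $K$ it equals $q_s\,n(\{u,us\},K)$.

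Give the mass $1/n(K)$ to the set of embeddings of $W$ extending a fixed embedding of $K$. These masses are consistent. They define a measure on the embeddings of $W$ that is invariant under $\Gamma$ and under precomposition with $W$. It induces a $\Gamma$-invariant measure on the quotient by $W$, which is the set of apartments. The apartments containing a given chamber have mass one, so this is a sheet measure.

\medskip
(2) Give the surfaces hyperbolic metrics with geodesic boundary components of length one, so that the gluing maps are isometries. This defines a locally $\CAT(-1)$-metric on $M$, so $\Gamma$ is hyperbolic. The universal cover $X$ is a tree of pieces, the universal covers of the surfaces, glued along lines. Let $k_l\ge2$ be the number of pieces adjacent to a line $l$.

Let $P$ be a connected union of pieces that contains exactly two pieces along each line it meets. In the hyperbolic metric, $P$ is a convex hyperbolic plane, so its boundary is a circle. It is also convex in the given metric: a path leaving $P$ through a line must return through the same line, and that line is a geodesic. Hence $P$ is a sheet.

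Let $K$ be a finite connected union of pieces with at most two pieces along each line. To the set of such sheets $P\supset K$, give the mass $\prod_l(k_l-1)^{-1}$, where $l$ runs over the lines along which $K$ has two pieces. These masses are consistent and $\Gamma$-invariant, and the sheets containing a given piece have mass one. They define a sheet measure.

In both cases, Theorem \ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{NSY2}

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, {\it Buildings: Theory and Applications}, Springer, 2008.

\bibitem[BL]{BL} A. Bankovic and C. J. Leininger, Marked-length-spectral rigidity for flat metrics, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[BKS]{BKS} M. Bestvina, B. Kleiner and M. Sageev, Quasiflats in CAT(0) 2-complexes, Algebr. Geom. Topol. 16 (2016).

\bibitem[BM]{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, J. Amer. Math. Soc. 4 (1991).

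\bibitem[Bi]{Bi} K. Biswas, On Moebius and conformal maps between boundaries of CAT($-1$) spaces, Ann. Inst. Fourier 65 (2015).

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, {\it Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem[BK]{BK} K. Burns and A. Katok, Manifolds with non-positive curvature, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[Co]{Co} D. Constantine, Marked length spectrum rigidity in nonpositive curvature with singularities, Indiana Univ. Math. J. 67 (2018).

\bibitem[CL]{CL} D. Constantine and J.-F. Lafont, Marked length rigidity for Fuchsian buildings, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem[Cr]{Cr} C. B. Croke, Rigidity for surfaces of non-positive curvature, Comment. Math. Helv. 65 (1990).

\bibitem[CFF]{CFF} C. Croke, A. Fathi and J. Feldman, The marked length-spectrum of a surface of nonpositive curvature, Topology 31 (1992).

\bibitem[FL]{FL} D. Finamore and M. Leguil, A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards, preprint, 2025.

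\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre and G. P. Paternain, Marked length spectrum rigidity for Anosov surfaces, Duke Math. J. 174 (2025).

\bibitem[HP]{HP} S. Hersonsky and F. Paulin, On the rigidity of discrete isometry groups of negatively curved spaces, Comment. Math. Helv. 72 (1997).

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, {\it Dimension Theory}, Princeton Univ. Press, 1941.

\bibitem[Kl]{Kl} B. Kleiner, The local structure of length spaces with curvature bounded above, Math. Z. 231 (1999).

\bibitem[LN1]{LN1} A. Lytchak and K. Nagano, Geodesically complete spaces with an upper curvature bound, Geom. Funct. Anal. 29 (2019).

\bibitem[LN2]{LN2} A. Lytchak and K. Nagano, Topological regularity of spaces with an upper curvature bound, J. Eur. Math. Soc. 24 (2022).

\bibitem[LS]{LS} A. Lytchak and S. Stadler, Curvature bounds of subsets in dimension two, arXiv:2105.00726.

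\bibitem[NSY1]{NSY1} K. Nagano, T. Shioya and T. Yamaguchi, Two-dimensional metric spaces with curvature bounded above I, arXiv:2102.00623.

\bibitem[NSY2]{NSY2} K. Nagano, T. Shioya and T. Yamaguchi, Two-dimensional metric spaces with curvature bounded above II, arXiv:2308.16398.

\bibitem[Ot1]{Ot1} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, Ann. of Math. 131 (1990).

\bibitem[Ot2]{Ot2} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Wu]{Wu} Y. Wu, Marked length spectrum rigidity for surface amalgams, preprint, 2023.

\end{thebibliography}

\end{document}
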